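# Strong convergence for hyperlinear groups with the Haagerup property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a countable group with the Haagerup property has matrix models converging strongly to its regular representation if and only if it is hyperlinear. This contains the MF theorems of Haagerup–Thorbjørnsen for free groups and of Tikuisis–White–Winter for amenable groups. It also covers all real and complex hyperbolic lattices, all countable subgroups of $GL_2$ over a field, and all free-by-cyclic groups. For free groups the method gives a short deterministic construction of strongly convergent representations. No random matrix theory is used.

## 1. Introduction

Biane [Bi] and Benaych-Georges–Nechita [BN] constructed non-random asymptotically free matrices. They use the elements
$$M_r(n,t)=n^{-r/2}\sum(0\,a_1\cdots a_r),\qquad a_1,\dots,a_r\in[1,nt]\text{ distinct integers},$$
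acting in the regular representation of a symmetric group. These matrices reproduce the moments of their limit but not its norms, since the trivial representation contributes an eigenvalue of order $n^{r/2}$. We ask when a model for the moments can be repaired to give a model for the norms.

Let $\Gamma$ be a countable group with regular representation $\lambda$. Write $\operatorname{tr}$ and $\|\cdot\|_2$ for the normalized trace and Hilbert–Schmidt norm. A **strong model** of $\Gamma$ is a sequence of maps $u_n:\Gamma\to U(N_n)$ such that, for all $g,h\in\Gamma$ and $x\in\mathbb C[\Gamma]$,
$$\|u_n(gh)-u_n(g)u_n(h)\|\to0,\qquad \operatorname{tr}u_n(g)\to\delta_{g,1},\qquad \|u_n(x)\|\to\|\lambda(x)\|.$$
If one exists, then $C_r^*(\Gamma)$ is MF in the sense of Blackadar and Kirchberg. The group is **hyperlinear** if the first two conditions can be met with $\|\cdot\|_2$ in place of the operator norm. Sofic groups, and in particular linear groups, are hyperlinear.

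### Previous results

Strong models were known for the following groups.

- Free groups [HT], also by permutations [BC], and limit groups [LM].
- Amenable groups [TWW].
- Right-angled Artin groups, and hence virtually special groups [MT].
- Various semidirect products, amalgams, graph products and wreath products built from these [RS, S2, GKMP, GJKPR, GKM]. In particular, [GKM] treats certain families of free-by-cyclic groups.

In several of these cases the models are genuine representations. The non-amenable cases ultimately rest on random matrices.

Even for free groups, the surveys [Ma, §2.2] and [Pe] record that no explicit strongly convergent sequence is known. O'Donnell and Wu [OW] give a polynomial-time derandomization of the random construction.

### New results

A group has the **Haagerup property** if the constant function $1$ is a pointwise limit of normalized positive definite functions vanishing at infinity.

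Let $\mathcal Q$ be the universal UHF algebra and $\mathcal Q_\omega$ its norm ultrapower. Put $J=\{x\in\mathcal Q_\omega:\|x\|_2=0\}$. Then $\mathcal Q_\omega/J=\mathcal R^\omega$ is the tracial ultrapower of the hyperfinite II$_1$ factor.

**Theorem A.** *Let $\Gamma$ be a countable group with the Haagerup property. Every unital trace-preserving $*$-homomorphism $\theta:C_r^*(\Gamma)\to\mathcal R^\omega$ lifts to a unital $*$-homomorphism $C_r^*(\Gamma)\to\mathcal Q_\omega$. In particular, $\Gamma$ has a strong model if and only if it is hyperlinear.*

Neither exactness nor residual finiteness is assumed.

**Corollary B.** *The following countable groups have strong models:*

1. *discrete subgroups of finite products of the groups $SO(n,1)$ and $SU(n,1)$;*
2. *subgroups of $GL_2(K)$ for any field $K$, such as $SL_2(\mathbb Z[1/p])$, $SL_2(\mathbb Q)$ and the Hilbert modular groups;*
3. *groups with a free normal subgroup and amenable quotient, including all free-by-cyclic groups;*
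4. *wreath products $G\wr H$ of sofic groups with the Haagerup property.*

*Proof.* For the Haagerup property, see [CCJJV] for (1) and (3), [GHW] for (2), and [CSV] for (4). The groups in (1) and (2) are linear. Those in (3) and (4) are sofic by [ES] and [HS]. ∎

To my knowledge each item is new in this generality, and no strong models were known for cocompact lattices in $SU(n,1)$, $n\ge2$, or for irreducible lattices of higher rank. By the standard argument recalled in [GKMP, §1], $\operatorname{Ext}(C_r^*(\Gamma))$ is not a group for any non-amenable hyperlinear $\Gamma$ with the Haagerup property.

**Theorem C.** *Permutation representations of a finitely generated free group, with sufficiently large girth, become strongly convergent unitary representations after the deterministic perturbation (5.1), which has rank $o(N)$ in dimension $N$.*

Section 5 gives the precise statement and a proof independent of Theorem A. Section 6 repairs the model of [BN].

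These results have limits. Theorem A does not cover infinite groups with property (T). Its models cannot always be genuine representations, since some of the groups covered are finitely generated and not residually finite. Theorem C uses a spectral projection and Gram–Schmidt, with no sampling or search over candidate models, but it does not give closed formulas for the matrix entries.

### Method

As in Schafhauser's proof [S1] of the theorem of [TWW], the universal coefficient theorem (UCT) lifts $\theta$ after an auxiliary representation has been added. In the nuclear case that representation can be absorbed. In our case absorption theorems do not apply to it.

The main new step, Proposition 2, deforms the auxiliary representation to a multiple of the regular one, which can be absorbed by counting dimensions. Gluing along a deformation goes back to Voiculescu [Vo]. It has been used for extension and lifting problems by Manuilov–Thomsen [MTh] and Shulman [Sh].

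## 2. Conventions and a gluing estimate

Constants implicit in $O(\cdot)$ are absolute. We write $\lambda^\infty$ for the countably infinite multiple of $\lambda$.

A unitary representation is *tempered* if it extends to $C_r^*(\Gamma)$. By Fell's absorption principle, the tensor product of a tempered representation with any unitary representation is tempered.

A *positive definite map* $\kappa:\Gamma\to B(H)$ will mean a compression of a unitary representation to a subspace $H$. Thus $\kappa(1)=1$ and $\kappa(g^{-1})=\kappa(g)^*$. Such maps are closed under direct sums, tensor products, and combinations $\sum d_j\kappa_jd_j$ with $d_j\ge0$ and $\sum d_j^2=1$.

Standard C\*-algebraic facts used without citation are in [BO].

**Lemma 1.** *In a unital C\*-algebra, let $u_j$ be finitely many contractions and let $d_j\ge0$ satisfy $\sum d_j^2=1$. Put*
$$u=\sum d_ju_jd_j,\qquad w=\sum u_jd_j^2,\qquad G=\big[d_i(u_i^*u_j-1)d_j\big]_{i,j}.$$
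*Then $u-w=\sum[d_j,u_j]d_j$, and*
$$\|u^*u-1\|\le\|G\|+2\|u-w\|+\|u-w\|^2.$$

*Proof.* The column $(d_j)$ is an isometry. Hence $\|u\|\le1$, and $w^*w-1=\sum_{i,j}d_iG_{ij}d_j$ has norm at most $\|G\|$. Now compare $u^*u$ with $w^*w$. ∎

## 3. Deforming the trivial representation

**Proposition 2.** *Let $\Gamma$ be a countably infinite group with the Haagerup property. Let $F\subset\Gamma$ be finite and $\varepsilon>0$. There are positive definite maps $\kappa_0,\dots,\kappa_m$ on a separable Hilbert space, with $m\ge1$, such that:*

1. *$\kappa_0=1\oplus\kappa'$, where $1$ is the trivial representation;*
2. *$\kappa_m$ is unitarily equivalent to $\lambda^\infty$;*
3. *for all $s\in F$ and all applicable $j$,*
$$\|\kappa_j(s)^*\kappa_j(s)-1\|\le\varepsilon,\qquad \|\kappa_{j+1}(s)-\kappa_j(s)\|\le\varepsilon.$$

We may assume $1\in F=F^{-1}$ and $\varepsilon<1$. It suffices to obtain $O(\varepsilon)$ in (3).

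Take a normalized positive definite function $\varphi_0\in c_0(\Gamma)$ close to $1$ on $F$. Put $\varphi=(1-\eta)\varphi_0+\eta\delta_1$ with $\eta>0$ small. Let $(H,\rho,\Omega)$ be the GNS triple of $\varphi$, and put $\xi_g=\rho(g)\Omega$. We arrange that
$$\|\xi_s-\Omega\|\le\varepsilon\qquad(s\in F).$$

The Gram matrix of $(\xi_g)$ is at least $\eta$. Hence $H$ is infinite-dimensional, and the Gram matrix of the *basic tensors* $\xi_{g_1}\otimes\cdots\otimes\xi_{g_k}$ is at least $\eta^k$. We call $g_1,\dots,g_k$ the *entries* of such a tensor.

We cannot assume that some tensor power of $\rho$ is tempered. However, high powers are almost tempered on subspaces of exponential size.

**Lemma 3.** *Fix an integer $C\ge1$. For all large $k$ the following holds. Suppose that a subspace $V\subset H^{\otimes k}$ lies in the span of at most $C^k$ basic tensors with entries in $F^{Ck}$. Then there is a tempered representation $\beta$ on $H^{\otimes k}$ with*
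$$\|(\beta(s)-\rho^{\otimes k}(s))P_V\|\le\varepsilon\qquad(s\in F).$$

*Proof.* Write $\alpha=\rho^{\otimes k}$. Add to the given tensors their translates under $\alpha(F)$. The hypotheses on the enlarged family hold with $(C+1)|F|$ in place of $C$, and we rename this constant $C$. Let $P$ be the projection onto the span of the enlarged family.

A unit vector in this span has coefficients of $\ell^1$-norm at most $(C/\eta)^{k/2}$. Put
$$\gamma_k=\sup\{|\varphi(h)|:h\in\langle F\rangle\setminus F^k\},$$
with $\sup\emptyset=0$. Then $\gamma_k\to0$. If $g\in\langle F\rangle\setminus F^{(2C+1)k}$ and $g_i,h_i\in F^{Ck}$, then $h_i^{-1}gg_i\notin F^k$. For such $g$ we obtain
$$\|P\alpha(g)P\|\le(C\gamma_k/\eta)^k.\tag{3.1}$$

Let $x=\sum_{s\in F}x_s\otimes s$ be self-adjoint, with matrix coefficients of any size, and suppose $\|\lambda(x)\|\le1$. For an integer $M\ge1$, the element $x^{2Mk}$ is supported in $F^{2Mk}$, and all its coefficients have norm at most $1$. Jensen's inequality and (3.1) give
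$$\|P\alpha(x)P\|^{2Mk}\le\|P\alpha(x^{2Mk})P\|\le|F|^{(2C+1)k}+\big(|F|^{2M}C\gamma_k/\eta\big)^k.$$

Given $\delta\in(0,1)$, first choose $M$ with $2|F|^{2C+1}\le(1+\delta)^{2M}$. Then take $k$ so large that $|F|^{2M}C\gamma_k\le\eta$. It follows that $\|P\alpha(x)P\|\le1+\delta$. The usual $2\times2$ matrix trick removes the self-adjointness assumption. So the map $\lambda(s)\mapsto P\alpha(s)P$ on $\operatorname{span}\lambda(F)$ has completely bounded norm at most $1+\delta$.

By the extension and factorization theorem for completely bounded maps [BO, Appendix B],
$$P\alpha(s)P=v_1^*\beta(s)v_2\qquad(s\in F).$$
Here $\beta$ is a tempered representation on a separable space, and the $v_i$ are operators defined on $\operatorname{ran}P$ with $\|v_i\|^2\le1+\delta$.

Taking $s=1$ gives $v_1^*v_2=1$. Therefore $\|v_1-v_2\|^2\le2\delta$ and $v_2^*v_2\ge(1+\delta)^{-1}$. Both $v_i$ are thus within $O(\sqrt\delta)$ of a single isometry $v$.

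Add $\lambda^\infty$ to $\beta$ and extend $v$ to a unitary defined on $H^{\otimes k}$. We may then regard $\beta$ as acting on $H^{\otimes k}$, with $\|P(\beta(s)-\alpha(s))P\|=O(\sqrt\delta)$. For a unit vector $\xi\in V$, both $\xi$ and $\alpha(s)\xi$ lie in $\operatorname{ran}P$. Hence
$$\|\beta(s)\xi-\alpha(s)\xi\|^2=2-2\operatorname{Re}\langle\beta(s)\xi,\alpha(s)\xi\rangle=O(\sqrt\delta).$$
Choose $\delta$ small enough. ∎

*Proof of Proposition 2.* Put $R=\lceil1/\varepsilon\rceil$ and $C=(5|F|)^R$. Fix $k\ge1$ for which Lemma 3 applies.

**Step 1: removing tensor factors one at a time.** Let $p$ be the projection onto $\mathbb C\Omega$, and let $\rho'$ be the compression of $\rho$ to $\Omega^\perp$. Put $H_j=H^{\otimes j}\otimes\Omega^{\otimes(k-j)}$. For $0\le j\le k$ define
$$\alpha_j=\rho^{\otimes j}\oplus\bigoplus_{i=j}^{k-1}\rho^{\otimes i}\otimes\rho'
\quad\text{on}\quad H^{\otimes k}=H_j\oplus\bigoplus_{i=j}^{k-1}(H_{i+1}\ominus H_i).$$
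These maps are positive definite. Moreover $\alpha_0$ fixes $\Omega^{\otimes k}$, $\alpha_k=\rho^{\otimes k}$, and
$$\alpha_{j+1}(s)-\alpha_j(s)=\rho(s)^{\otimes j}\otimes D(s)\otimes p^{\otimes(k-j-1)},\tag{3.2}$$
where $D(s)=(\rho(s)-1)p+p\rho(s)(1-p)$. The range of $D(s)$ lies in $\operatorname{span}(\Omega,\xi_s)$. For $s\in F$,
$$\|\alpha_{j+1}(s)-\alpha_j(s)\|\le2\varepsilon,\qquad\|\alpha_j(s)^*\alpha_j(s)-1\|\le\varepsilon^2.\tag{3.3}$$

We next confine this deformation to a subspace to which Lemma 3 applies.

**Step 2: a filtration.** Put $V_0=H_0$. For $1\le n\le kR$ put
$$V_n=\sum_{s\in F}\ \sum_{\substack{0\le j\le k\\|n-jR|\le R}}\alpha_j(s)V_{n-1}.$$
These spaces increase, because $1\in F$.

Let $l=l(n)=\min(k,\lfloor n/R\rfloor+1)$. We claim that $V_n$ lies in the span of at most $(5|F|)^n$ basic tensors that belong to $H_l$ and have entries in $F^n$.

Indeed, the indices used at step $n$ satisfy $l-2\le j\le l$. The operator $\alpha_l(s)$ sends a basic tensor in $H_l$ to another one. By (3.2), passing from $\alpha_l$ to $\alpha_j$ introduces at most four more, all in $H_l$. The claim follows by induction.

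Thus Lemma 3 applies to $V=V_{kR}$. Let $\beta$ be the representation it provides.

Call $V_0$ layer $0$, call $V_n\ominus V_{n-1}$ layer $n$, and call $V^\perp$ layer $kR+1$. Since $F=F^{-1}$, the construction gives the following property.

> **(∗)** If $a<n<b$ and $|n-jR|\le R$, then for $s\in F$ both blocks of $\alpha_j(s)$ between layers $a$ and $b$ vanish.

**Step 3: gluing.** For $0\le j\le k$, let $d_j$ act on layer $n\le kR$ as the scalar
$$\cos\Big(\frac\pi2\Big(\frac nR-j\Big)\Big)\quad\text{if }|n-jR|\le R,$$
and as $0$ otherwise. On $V^\perp$ let $d_k=1$ and let the other $d_j$ vanish. Then $\sum d_j^2=1$.

For $0\le r\le k$, put $d_{r,r}=(d_0^2+\dots+d_r^2)^{1/2}$, and put $d_{r,j}=d_j$ for $j>r$. Define
$$T_r=\sum_{j\ge r}d_{r,j}\alpha_jd_{r,j},\qquad w_r=\sum_{j\ge r}\alpha_jd_{r,j}^2.$$

Fix $s\in F$. The scalar defining $d_{r,j}$ changes by at most $\pi/(2R)$ between adjacent layers. It changes only when both layers lie in $I_j=[(j-1)R,(j+1)R]$. By (∗), the commutator $[d_{r,j},\alpha_j(s)]$ is therefore block tridiagonal, is supported on the layers in $I_j$, and has norm at most $\pi/R$. Grouping the indices $j$ modulo $3$ gives
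$$\|T_r(s)-w_r(s)\|\le3\pi/R.$$

Now consider the matrix $G$ of Lemma 1, and let $i<j$. By (∗), the ranges of $d_{r,i}$ and $\alpha_i(s)d_{r,i}$ lie in layers at most $(i+1)R$. The ranges of $d_{r,j}$ and $\alpha_j(s)d_{r,j}$ lie in layers at least $(j-1)R$. Hence $G_{ij}=0$ whenever $|i-j|\ge3$. By (3.3), the entries on the remaining five diagonals have norm at most $5\varepsilon$. So $\|G\|\le25\varepsilon$.

Finally, $w_r-w_{r+1}=(\alpha_r-\alpha_{r+1})d_{r,r}^2$. Together these estimates give
$$\|T_r(s)^*T_r(s)-1\|=O(\varepsilon),\qquad\|T_{r+1}(s)-T_r(s)\|=O(\varepsilon).\tag{3.4}$$
The constants do not depend on $k$.

**Step 4: replacing the endpoint.** Let $\kappa_r$ be obtained from $T_r$ by replacing $\alpha_k$ with $\beta$ in the last summand. Then $\kappa_r$ is positive definite, $\kappa_0$ fixes $\Omega^{\otimes k}$, and $\kappa_k=\beta$.

For $s\in F$, put $Y_r=T_r(s)-\alpha_k(s)$ and $\Delta=\beta(s)-\alpha_k(s)$. The operators $d_{r,j}$ for $j<k$, and $1-d_{r,k}$, are supported on $V_{kR-1}$. Also $\alpha_k(s^{\pm1})V_{kR-1}\subset V$. Hence $Y_r=P_VY_rP_V$.

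We have $\|Y_r\|\le2$, $\|\Delta P_V\|\le\varepsilon$ and $\|P_V\Delta\|\le\varepsilon$. It follows that
$$\|\kappa_r(s)-\beta(s)-Y_r\|=\|d_{r,k}\Delta d_{r,k}-\Delta\|\le2\varepsilon$$
and
$$\|(\beta(s)+Y_r)^*(\beta(s)+Y_r)-T_r(s)^*T_r(s)\|=\|\Delta^*Y_r+Y_r^*\Delta\|\le4\varepsilon.$$
So (3.4) also holds for the $\kappa_r$.

Add $\lambda^\infty$ to every $\kappa_r$. By Voiculescu's absorption theorem for $C_r^*(\Gamma)$, the endpoint $\beta\oplus\lambda^\infty$ is within $\varepsilon$ on $F$ of a unitary conjugate of $\lambda^\infty$. Append this conjugate to the chain. ∎

## 4. Proof of Theorem A

For finite $\Gamma$ the statement is the standard lifting of matrix units, so assume that $\Gamma$ is infinite.

Write $A=C_r^*(\Gamma)$, let $\tau$ be its canonical trace, and let $q:\mathcal Q_\omega\to\mathcal R^\omega$ be the quotient map. Since $\tau$ is faithful, $\theta$ is injective. We identify $g\in\Gamma$ with $\lambda(g)\in A$.

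We use Kirchberg's $\varepsilon$-test [KR, Lemma 3.1] in the following form. Consider countably many conditions $\|P(x)\|=c$ or $\|P(x)\|_2=c$, where the $P$ are $*$-polynomials with coefficients in $\mathcal Q_\omega$, in countably many variables with prescribed norm bounds. If every finite set of conditions can be satisfied to arbitrary precision, then all can be satisfied exactly. The same holds in $M_2(\mathcal Q_\omega)$.

For every separable C\*-subalgebra $D\subset\mathcal Q_\omega$ there exist:

- **(a)** a positive contraction $e\in J$ that commutes with $D$ and acts as a unit on $D\cap J$;
- **(b)** a projection $p\in J$ that acts as a unit on $D\cap J$;
- **(c)** a unital copy of $\mathcal Q$ in $\mathcal Q_\omega$ that commutes with $D$.

For (a), apply the test to a quasicentral approximate unit. For (b), represent $e$ by positive matrices $e_n$ and take their spectral projections for $(\|e_n\|_2^{1/2},\infty)$. For (c), represent countably many generators of $D$ in matrix subalgebras of $\mathcal Q$ and use the relative commutants of these subalgebras.

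### Step 1: a lift after stabilization

Choose a separable unital $D\subset\mathcal Q_\omega$ with $q(D)=\theta(A)$, and take $e$ as in (a). Set
$$\psi(a)=(1-e)c+\tau(a)e,\qquad\text{where }c\in D,\ q(c)=\theta(a).$$
This is a well-defined unital completely positive lift of $\theta$.

Projections and unitaries in matrix algebras over $\mathcal R^\omega$ lift to projections and unitaries over $\mathcal Q_\omega$. Choose such lifts for the images under $\theta$ of countably many generators of $K_*(A)$. Let $E_0$ be the C\*-algebra generated by their entries, by $\psi(A)$, and by one nonzero element of $J$. Then $q(E_0)=\theta(A)$, and $K_*(E_0)\to K_*(A)$ is onto.

Take a unital copy $\mathcal Q_1$ of $\mathcal Q$ commuting with $E_0$, and put
$$B=\overline{\operatorname{span}}\,(E_0\cap J)\mathcal Q_1\cong(E_0\cap J)\otimes\mathcal Q,\qquad E=E_0+B.$$
Then $B=E\cap J\ne0$. We obtain an extension of separable C\*-algebras
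$$0\to B\to E\to A\to0$$
with completely positive section $\psi$. Both of its boundary maps in K-theory vanish, and $K_*(B)$ is divisible.

By Higson–Kasparov and Tu ([HK], [Tu, Proposition 10.7]), the reduced C\*-algebra of a countable group with the Haagerup property satisfies the UCT. Thus there is an exact sequence
$$0\to\operatorname{Ext}^1_{\mathbb Z}(K_*(A),K_*(B))\to KK^1(A,B)\to\operatorname{Hom}(K_*(A),K_{*+1}(B))\to0,$$
in which the class of an extension maps to its boundary maps. The left-hand group vanishes by divisibility. So our extension has class zero.

By Kasparov's theorem, $KK^1(A,B)$ is the group of semisplit extensions of $A$ by $B\otimes\mathcal K$, modulo unitary equivalence and addition of split extensions [Bl, §§15.6–15.7, 17.6, 18.5]. Hence our extension, once stabilized, splits after adding a split extension.

Write $\mathcal L$ and $\mathcal K$ for the adjointable and compact operators on a Hilbert module. The conclusion is that there are a countably generated Hilbert $B$-module $X$ and $*$-homomorphisms
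$$\sigma:A\to\mathcal L(X),\qquad\Phi:A\to\mathcal L(B\oplus X),$$
not necessarily unital, such that
$$\Phi(a)-\psi(a)\oplus\sigma(a)\in\mathcal K(B\oplus X)\qquad(a\in A).\tag{4.1}$$
Here $E$ acts on $B$ by left multiplication.

Write $X=X_1\oplus X_0$ with $X_1=\sigma(1)X$. Add to both $\sigma$ and $\Phi$ the representations $\lambda^\infty\otimes1$ and $0$, each on a copy of $\ell^2\otimes B$. By Kasparov's stabilization theorem we may then assume $X_1\cong X_0\cong\ell^2\otimes B$.

### Step 2: making the added representation regular

Fix a finite set $F\subset\Gamma$ and $\varepsilon>0$. Take $\kappa_0,\dots,\kappa_m$ from Proposition 2, acting on a Hilbert space $L$.

Dilate $\kappa_j$ and apply Fell's principle. This shows that $g\mapsto\sigma(g)\otimes\kappa_j(g)$ extends to a unital completely positive map $\sigma\otimes\kappa_j:A\to\mathcal L(X_1\otimes L)$. On
$$Y=B\oplus(X_1\otimes L)\oplus X_0$$
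define completely positive contractions
$$\Psi_0=\Phi\oplus(\sigma\otimes\kappa'),\qquad\Psi_j=\psi\oplus(\sigma\otimes\kappa_j)\oplus0\quad(1\le j\le m).$$
The first formula uses the decomposition $\kappa_0=1\oplus\kappa'$. By (4.1), the second formula also holds for $j=0$ modulo $\mathcal K(Y)$.

For a completely positive contraction $T$ on $A$, define a unital completely positive map on $A\oplus\mathbb C$ by $T^+(a,c)=T(a)+c(1-T(1))$. Let $z=(s,\pm1)$ with $s\in F$, and put $u_j=\Psi_j^+(z)$. Then $\|u_0^*u_0-1\|\le\varepsilon$. For $|i-j|\le1$, the norm of $u_i^*u_j-1$ modulo $\mathcal K(Y)$ is at most $2\varepsilon$.

Choose $f_0,\dots,f_{m-1}$ with $f_{j+1}f_j=f_j$ from an approximate unit of $\mathcal K(Y)$ that is quasicentral for all these $u_j$. Put $f_{-1}=0$, $f_m=1$, and
$$d_j=(f_j-f_{j-1})^{1/2},\qquad\Psi=\sum_{j=0}^md_j\Psi_jd_j.$$
Then $d_id_j=0$ for $|i-j|\ge2$.

Keep $m$ fixed and move the $f_j$ out along the approximate unit. All commutators $[d_i,u_j]$ tend to zero. For $j\ge1$, the products of $d_j$ with any fixed compact operator also tend to zero.

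In Lemma 1 we therefore have $\|u-w\|\to0$, and $G_{ij}\to0$ for $|i-j|\ge2$. The other entries satisfy $\limsup\|G_{ij}\|\le2\varepsilon$. For a suitable choice of the $f_j$, it follows that
$$\|\Psi^+(z)^*\Psi^+(z)-1\|\le7\varepsilon\qquad\text{for all }z=(s,\pm1),\ s\in F.$$

The Schwarz inequality now gives $\|\Psi^+(yz)-\Psi^+(y)\Psi^+(z)\|\le\sqrt{7\varepsilon}\,\|y\|$. Take $y=(a,0)$ and average over the two signs:
$$\|\Psi(as)-\Psi(a)\Psi(s)\|\le\sqrt{7\varepsilon}\,\|a\|\qquad(a\in A,\ s\in F).\tag{4.2}$$
Moreover, $\Psi-\Psi_m$ takes values in $\mathcal K(Y)$.

Fell's unitary $x\otimes\delta_h\mapsto\sigma(h)^{-1}x\otimes\delta_h$ conjugates $\sigma\otimes\lambda$ to $1\otimes\lambda$. We can therefore identify
$$Y=\ell^2(I)\otimes B,\qquad I=\{*\}\sqcup(\Gamma\times\mathbb N)\sqcup\mathbb N,$$
in such a way that $\Psi_m=\Lambda\circ\psi$. Here $\Lambda:E\to\mathcal L(Y)$ is the $*$-homomorphism
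$$\Lambda(y)=y\oplus\big(\lambda^\infty(\theta^{-1}q(y))\otimes1\big)\oplus0.$$
Thus $\Psi$ takes values in the C\*-algebra $E'=\Lambda(E)+\mathcal K(Y)$.

### Step 3: absorbing the regular representation

We construct a $*$-homomorphism $E'\to M_2(\mathcal Q_\omega)$. By (b), there is a projection $p\in J$ acting as a unit on $B$. The next lemma is an elementary relative of Popa's local quantization principle.

**Lemma 4.** *There are $x_1,x_2,\ldots\in\mathcal Q_\omega$ such that, for all $g\in\Gamma$ and all $n,n'$,*
$$x_n^*\psi(g)x_{n'}=\delta_{g,1}\delta_{n,n'}\,p,\qquad p\,\psi(g)x_n=0.$$

*Proof.* By the $\varepsilon$-test, it suffices to treat $n,n'\le n_0$ and $g$ in a finite set $S$ containing $1$.

Represent $p$ by projections, and each $\psi(g)$ by contractions $y_g$ with $y_1=1$, in matrix subalgebras $M_N\subset\mathcal Q$ with $N\to\infty$. We suppress the sequence index. Along $\omega$, the projection has rank $b=o(N)$, and $\operatorname{tr}y_g\to0$ for $g\ne1$.

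Choose $n_0b$ unit vectors successively. At each stage let $Z$ be the orthogonal complement of the spaces $y_g^*(\operatorname{ran}p)$ and the vectors $y_gv'$, $y_g^*v'$, where $g\in S$ and $v'$ has already been chosen. The codimension of $Z$ is at most $(2n_0+1)|S|b=o(N)$.

Let $T$ be the compression of $y_g$ to $Z$, and put $r=\dim Z$. The mean of $|\langle y_gv,v\rangle|^2$ over the unit sphere of $Z$ is
$$\frac{|\operatorname{Tr}T|^2+\operatorname{Tr}T^*T}{r(r+1)}.$$
For $g\ne1$ this is $o(1)$, uniformly over the stages. We can thus choose the next vector $v\in Z$ with $\langle y_gv,v\rangle=o(1)$ for all $g\in S\setminus\{1\}$.

The chosen vectors are orthonormal. For $g\neq1$, the compression of $y_g$ to their span is diagonal and has norm $o(1)$. Let $x_n$ map an orthonormal basis of $\operatorname{ran}p$ onto the $n$th batch of $b$ vectors, and let it vanish on $\ker p$. ∎

We have $Bx_n=Bpx_n=0$. Since $\psi$ is multiplicative modulo $B$, this gives $\psi(g)\psi(h)x_n=\psi(gh)x_n$. Define columns indexed by $I$:
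$$c_*=\binom p0,\qquad c_{(h,n)}=\binom{\psi(h)x_n}0,\qquad c_n=\binom0{x_n}.$$
They satisfy $c_i^*c_j=\delta_{ij}p$. Hence $\Theta_0(e_{ij}\otimes b)=c_ibc_j^*$ defines a $*$-homomorphism $\Theta_0:\mathcal K(Y)\to M_2(J)$. We claim that
$$(y\oplus0)\,\Theta_0(T)=\Theta_0(\Lambda(y)T)\qquad(y\in E,\ T\in\mathcal K(Y)).\tag{4.3}$$

It suffices to take $T=e_{ij}\otimes b$. For $i=*$ the identity follows from $ypb=pyb$. For $i\in\mathbb N$ both sides vanish. For $i=(h,n)$, both sides vanish if $y\in B$, while $\psi(g)\oplus0$ sends $c_{(h,n)}$ to $c_{(gh,n)}$. Since $B$ and $\psi(\Gamma)$ span a dense subspace of $E$, this proves (4.3).

Suppose $\Lambda(y)$ is compact. Its middle summand is an infinite repeat, so $q(y)=0$. Then $y\in B$ and $\Theta_0(\Lambda(y))=y\oplus0$. Together with (4.3), this shows that
$$\Theta(\Lambda(y)+T)=(y\oplus0)+\Theta_0(T)$$
is a well-defined $*$-homomorphism $E'\to M_2(\mathcal Q_\omega)$.

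The completely positive contraction $\Theta\circ\Psi$ lifts $\theta\oplus0$ and satisfies (4.2). Now let $F$ and $\varepsilon$ vary. Apply the $\varepsilon$-test to the values of these maps on a countable dense $\mathbb Q(i)$-$*$-subalgebra of $A$. This yields a $*$-homomorphism
$$\Pi:A\to M_2(\mathcal Q_\omega)\quad\text{lifting }\theta\oplus0.$$

### Step 4: making the lift unital

Every nonzero corner of $M_2(\mathcal Q)$ is isomorphic to $\mathcal Q$. So every nonzero corner of $M_2(\mathcal Q_\omega)$ is isomorphic to $\mathcal Q_\omega$. Since $\Pi$ is unital into one such corner, $A$ maps unitally into all of them.

Give $M_2(\mathcal Q_\omega)$ the trace for which $1\oplus0$ has trace $1$. Fix a rational $\delta\in(0,1)$. By (c), there is a projection $r\in\mathcal Q_\omega$ of trace $1-\delta$ commuting with the entries of $\Pi(A)$.

The projection $r\Pi(1)$ has trace $1-\delta$. Enlarge it to a projection $P$ represented by matrix projections of trace exactly $1$. Add to $r\Pi$ a unital homomorphism into the corner of $P-r\Pi(1)$. The resulting homomorphism $\Pi'$ satisfies $\Pi'(1)=P$ and
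$$\|\Pi'(a)-\psi(a)\oplus0\|_2\le2\sqrt\delta\,\|a\|.$$

Two matrix projections $P_1,P_2$ of equal rank are conjugate by a unitary $u$ with $\|u-1\|_2=O(\|P_1-P_2\|_2)$. Conjugating $P$ to $1\oplus0$ in this way gives a unital homomorphism $A\to\mathcal Q_\omega$ that lifts $\theta$ up to $O(\sqrt\delta)$ in $\|\cdot\|_2$ on the unit ball. A final application of the $\varepsilon$-test gives an exact unital lift.

If $\Gamma$ is hyperlinear, then some $\theta$ exists. Its lift preserves the trace and is injective, hence isometric. Represent the images of the group elements by unitary matrices and pass to a subsequence. This gives a strong model. The converse is immediate. ∎

## 5. A deterministic construction for free groups

Let $\Gamma$ be free on $a_1,\dots,a_d$, and let $\Gamma_j$ be its ball of radius $j$. Haagerup's inequality [Ha] says that $\|\lambda(y)\|\le(k+1)\|y\|_{\ell^2}$ when $y$ is supported on words of length $k$.

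Enumerate as $y_1,y_2,\ldots$ the elements of $\mathbb Q(i)[\Gamma]$ that are supported on words of a single length $k$ and have $\ell^2$-norm at most $1/(2k+2)$. Then $\|\lambda(y_i)\|\le1/2$. We also have the following criterion.

> **(†)** A unitary representation $\nu$ with $\|\nu(y_i)\|\le1$ for all $i$ is tempered.

Indeed, such a representation satisfies $\|\nu(x)\|\le2(k+1)^2\|\lambda(x)\|$ for $x$ supported in $\Gamma_k$. Apply this to $(x^*x)^m$, take $2m$th roots, and let $m\to\infty$.

### The construction

For each $n$, let $\sigma=\sigma_n$ be a permutation representation on $\mathbb C^N$ in which no nontrivial word of length at most
$$L_n=2n^2\big(1+\max_{i\le n}\deg y_i\big)$$
has a fixed point. For $d=2$, one can use left multiplication on $SL_2(\mathbb Z/4^{L_n}\mathbb Z)$ by Sanov's free generators $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$.

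1. Let $V_0$ be the spectral subspace of $h=\sum_{i\le n}\sigma(y_i^*y_i)^{n^2}$ for $[1,\infty)$. Put
$$V_j=\operatorname{span}\sigma(\Gamma_j)V_0,\qquad\vartheta=\frac\pi{2n}\sum_{j=0}^{n-1}P_{V_j}.$$
2. Greedily choose a maximal set $Z$ of points at pairwise distances greater than $2n$ in the Schreier graph.
3. By Gram–Schmidt, choose isometries $w_1,\dots,w_d:V_n\to\ell^2(Z)\cap V_{3n}^\perp$ with orthogonal ranges. Extend them by zero.

Define a unitary representation $U_n$ of $\Gamma$ by
$$U_n(a_i)=\sigma(a_i)\exp(w_i\vartheta-\vartheta w_i^*).\tag{5.1}$$

**Theorem C (precise form).** *Step 3 is possible for all large $n$. Moreover $\operatorname{rank}(U_n(a_i)-\sigma(a_i))=o(N)$, and $(U_n)$ is a strong model of $\Gamma$.*

*Proof.* **Dimensions.** The girth assumption gives
$$\dim V_0\le\operatorname{Tr}h=N\sum_{i\le n}\tau\big((y_i^*y_i)^{n^2}\big)\le n4^{-n^2}N.$$
Also $\dim V_j\le|\Gamma_j|\dim V_0$ and $|Z|\ge N/|\Gamma_{2n}|$. Hence $|Z|-\dim V_{3n}\ge d\dim V_n$ for large $n$, so Step 3 is possible.

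The perturbation has rank at most $2\dim V_n=o(N)$. Therefore $\operatorname{tr}U_n(g)\to\delta_{g,1}$. Since $\tau$ is faithful, $\liminf\|U_n(x)\|\ge\|\lambda(x)\|$. It remains to prove the upper bound.

We use two observations. First, Jensen's inequality gives
$$\|\sigma(y_i)|_{V_0^\perp}\|\le1\qquad(i\le n).\tag{5.2}$$
Second, let $P_0\le\dots\le P_n$ be projections, and suppose that a unitary $u$ and its inverse map each range into the next. Then $f=\frac1n\sum_{j<n}P_j$ satisfies $u^{\pm1}fu^{\mp1}\le f+1/n$, so $\|[u,f]\|\le1/n$. In particular, $\vartheta$ asymptotically commutes with $\sigma$.

**An infinite-dimensional model.** On $L=\mathbb C\Omega\oplus\ell^2(\Gamma)^d$, let $J_i$ send $\Omega$ to $\delta_{1,i}$, send $\delta_{1,i}$ to $-\Omega$, and kill the other basis vectors. Put
$$\rho_t(a_i)=(1\oplus\lambda^{\oplus d})(a_i)\,e^{tJ_i}.$$
This is a variant of the Pytlik–Szwarc deformation [PS].

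At $t=\pi/2$ the basis is permuted up to signs. The Schreier graph consists of $d$ Cayley trees, with the edge $(1,a_i)$ of the $i$th tree subdivided by the common vertex $\Omega$. This graph is a tree, so $\rho_{\pi/2}\cong\lambda$.

On $L\otimes\mathbb C^N$ define
$$\widetilde U_n(a_i)=(\rho_0(a_i)\otimes\sigma(a_i))\exp(J_i\otimes\vartheta).$$
We claim that
$$\limsup\|\widetilde U_n(x)\|\le\|\lambda(x)\|\qquad(x\in\mathbb C[\Gamma]).\tag{5.3}$$

The algebra $\mathcal T=C^*(\rho_0(\Gamma))+\mathcal K(L)$ is a split extension of the exact algebra $C_r^*(\Gamma)$ by the compact operators, so it is exact. The limsup in (5.3) can therefore be computed in $\mathcal T\otimes_{\min}D$, where $D\subset\prod M_N/\bigoplus M_N$ is generated by $\sigma(\Gamma)$ and $\vartheta$.

In an irreducible representation $\nu$ of $D$, the central element $\vartheta$ is a scalar $t$. The resulting representation of $\Gamma$ is $\rho_t\otimes(\nu\circ\sigma)$.

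- If $t=\pi/2$, the first factor is tempered.
- If $t<\pi/2$, choose a continuous function $0\le\chi\le1$ with $\chi(t)=1$ and $\chi(\pi/2)=0$. By (5.2), $\|\sigma(y_i)\chi(\vartheta)\|\le1$. So the second factor is tempered by (†).

Fell's principle now proves (5.3).

**Returning to finite dimensions.** For $0\le j\le n$ put
$$K_j=(\Omega\otimes V_{n+j})\oplus\operatorname{span}\{\delta_{g,i}\otimes\sigma(g)\xi:\ g\in\Gamma_j,\ i\le d,\ \xi\in V_n\}.$$
Define $W:K_n\to\mathbb C^N$ by
$$W(\Omega\otimes\xi)=\xi,\qquad W(\delta_{g,i}\otimes\sigma(g)\xi)=\sigma(g)w_i\xi.$$
The sets $\sigma(g)Z$ for $g\in\Gamma_n$ are disjoint, and $\sigma(g)w_i\xi\perp V_{2n}$. Hence $W$ is an isometry.

For $s=a_i^{\pm1}$ and $j<n$, the operator $\rho_0(s)\otimes\sigma(s)$ maps $K_j$ into $K_{j+1}$, and $W$ intertwines it there with $\sigma(s)$. The map $W$ also intertwines $J_i\otimes\vartheta$, which is supported on $K_0$, with $w_i\vartheta-\vartheta w_i^*$, which is supported on $WK_0$. Consequently, for $|g|\le k\le n$,
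$$U_n(g)W=W\widetilde U_n(g)\ \text{ on }K_{n-k},\qquad U_n(g)=\sigma(g)\ \text{ on }(WK_k)^\perp.\tag{5.4}$$

By the second observation, $f=\frac1n\sum_{j<n}P_{WK_j}$ asymptotically commutes with $U_n$. Let $\nu$ be an irreducible representation of the algebra generated by $U=(U_n)$ and $f$ in $\prod M_N/\bigoplus M_N$. Then $\nu(f)$ is a scalar $t$. We choose a continuous function $0\le\chi\le1$ with $\chi(t)=1$ as follows.

- If $t>0$, let $\chi$ vanish near $0$. For fixed $k$ and large $n$, the range of $\chi(f)$ lies in $WK_{n-k}$. By (5.3) and (5.4), $\nu\circ U$ is tempered.
- If $t=0$, let $\chi$ vanish near $1$. For fixed $k$ and large $n$, the range of $\chi(f)$ lies in $(WK_k)^\perp\subset V_0^\perp$. By (5.2), (5.4) and (†), $\nu\circ U$ is tempered.

Taking the supremum over $\nu$ gives $\limsup\|U_n(x)\|\le\|\lambda(x)\|$. ∎

## 6. Repairing the permutation model

Theorem 1 of [BN] states that the family $M_r(n,t)$ converges in moments to
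$$M_r(t)=t^{r/2}\mathsf U_r(t^{-1/2}M_1(t)).$$
Here $M_1$ is a free Brownian motion, and the $\mathsf U_r$ are the monic Chebyshev polynomials of the second kind on $[-2,2]$.

**Corollary D.** *Fix $0=t_0<t_1<\dots<t_d$. Let the $M_r(n,t_j)$ act in the regular representation of the symmetric group of $\{0,\dots,\lfloor nt_d\rfloor\}$. Along a subsequence there are integers $k_n$ and Hermitian matrices $M_r'(n,t_j)$, for $r\ge1$ and $1\le j\le d$, such that*
$$\|M_r'(n,t_j)-M_r(n,t_j)\otimes1_{k_n}\|_2\to0,$$
*and the trace and operator norm of every polynomial in the $M_r'(n,t_j)$ converge to those of the same polynomial in the $M_r(t_j)$.*

*Proof.* The normalized increments of $M_1(n,\cdot)$ converge in moments to a free semicircular family. Truncating their eigenvalues to $[-2,2]$ changes them by $o(1)$ in every normalized Schatten norm of finite exponent. By Hölder's inequality, the truncations define a free semicircular family $(s_j)$ in $\mathcal R^\omega$.

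Let $G$ be the semicircle distribution function. The elements $e^{2\pi iG(s_j)}$ are free Haar unitaries. By Theorem A they lift to generators $v_j$ of a copy of $C_r^*(\mathbb F_d)$ in $\mathcal Q_\omega$.

Identify the circle with $\mathbb R/\mathbb Z$. Let $c_\delta$ be the tent function that equals $0$ at $0$ and $1$, and equals $1$ at $1-\delta$. It is continuous on the circle and preserves Lebesgue measure. Hence the family $G^{-1}(c_\delta(v_j))$ has exactly the polynomial norms of a free semicircular family. As $\delta\to0$, its image in $\mathcal R^\omega$ tends to $(s_j)$ in $\|\cdot\|_2$.

The $\varepsilon$-test now gives self-adjoint lifts of the $s_j$ with the same polynomial norms. Represent them in amplifications of the original matrix algebras and pass to a subsequence. Rescale and sum these increments to obtain $M_1'(n,t_j)$, and put
$$M_r'(n,t_j)=t_j^{r/2}\mathsf U_r\big(t_j^{-1/2}M_1'(n,t_j)\big).$$
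By Theorem 1 of [BN], the original matrices satisfy this identity up to $o(1)$ in $\|\cdot\|_2$. The corollary follows. ∎
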